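# Localization of modules over admissible affine vertex algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Beilinson–Bernstein theorem for the simple affine vertex algebra $\mathcal L_k(\mathfrak g)$, for every simple Lie algebra $\mathfrak g$ and every admissible level $k$. It applies to all weak modules, with no assumption on gradings or weights. Their category is equivalent to a finite product of categories of twisted $\mathcal D$-modules on Kashiwara's flag scheme, namely those generated by solutions of the Bernstein–Gelfand–Gelfand equations. Restriction to the big cell gives an exact faithful functor to modules over a Weyl algebra. Hence every weak module has a free field realization, and every simple one is recovered from a simple module over a Weyl algebra of finite rank. We also prove that finitely generated weak modules are Noetherian for all quasi-lisse affine vertex algebras of non-critical level.

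**Contents.** Introduction · 1. Preliminaries · 2. Free field functors · 3. Averaging functors · 4. Tensoring with integrable modules · 5. Modules over quasi-lisse affine vertex algebras · 6. Localization at admissible level

## Introduction

At a positive integer level $k$, every weak $\mathcal L_k(\mathfrak g)$-module is a direct sum of integrable highest weight modules [DLM]. At the other admissible levels this fails, and the known results describe particular subcategories. Arakawa classified the highest weight modules [Ar2], and Zhu's algebra was computed in [AvE]. Simple positive energy weight modules were studied in [AFR] and [KR]. Futorny and Křižka [FK] constructed families with infinite-dimensional weight spaces by twisting functors, and obtained free field realizations of relaxed Verma modules by a Wakimoto functor. Alekseev and Liu [AL] recently showed that modules generated by their top degree component are induced from Zhu's algebra. For $\mathfrak{sl}_2$, the category of weight modules was described in [ACK].

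Each of these works requires a grading bounded from below or a weight decomposition. The aim of this paper is to describe the category $\mathcal E(\mathcal L_k(\mathfrak g))$ of all weak modules, and to realize every one of them in a module over a Weyl algebra.

Let $\mathrm{Pr}_k$ be the finite set of highest weights of $\mathcal L_k(\mathfrak g)$-modules. Let $\mathrm{Pr}_k^+$ consist of those $\lambda\in\mathrm{Pr}_k$ with $\langle\lambda+\widehat\rho,\alpha^\vee\rangle>0$ for all affine simple roots $\alpha$. The differential operators on the big cell of Kashiwara's flag scheme $X$ form a Weyl algebra $\mathcal A$ of infinite rank, and each weight $\nu$ makes a smooth $\mathcal A$-module $N$ into a $\widehat{\mathfrak g}$-module $N_\nu$. For $\nu\in\mathrm{Pr}_k$, the maximal submodule of the Verma module $M(\nu)$ is generated by $\operatorname{rank}\mathfrak g+1$ singular vectors. They define differential equations, which we call the *BGG equations*. We write $\mathrm{Sol}_\nu(N)$ for the space of their solutions in $N$. Our main result is the following (cf. Theorem 6.4).

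**Theorem A.** *Let $k$ be an admissible number for $\mathfrak g$. Localization gives an equivalence of categories*
$$\mathcal E(\mathcal L_k(\mathfrak g))\ \simeq\ \prod_{\lambda\in\mathrm{Pr}_k^+}\mathcal M^{\rm sol}(\mathcal D_\lambda),$$
*where $\mathcal M^{\rm sol}(\mathcal D_\lambda)$ is the category of $\mathcal D_\lambda$-modules on $X$ generated by global solutions of the BGG equations. These categories are closed under subquotients, and the inverse functor takes global solutions.*

On the big cell, localization with twist $\nu$ is a functor $\mathbb F_\nu$ to $\mathcal A$-modules. It gives the following free field realization (cf. Theorem 5.4, Lemma 6.1 and Corollary 6.5).

**Theorem B.** *Let $k$ be an admissible number for $\mathfrak g$.*

i) *The functor $\mathbb F=\bigoplus_{\nu\in\mathrm{Pr}_k}\mathbb F_\nu$ is exact and faithful on $\mathcal E(\mathcal L_k(\mathfrak g))$, and it preserves finite generation.*

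ii) *Every weak module $M$ embeds naturally into $\bigoplus_{\nu\in\mathrm{Pr}_k}\mathrm{Sol}_\nu(\mathbb F_\nu(M))$.*

iii) *After a twist by one of finitely many elements of the affine Weyl group, every simple weak module is the socle of $\mathrm{Sol}_\lambda(N)$. Here $\lambda\in\mathrm{Pr}_k^+$, and $N$ is a simple $\mathcal A$-module pulled back from a Weyl algebra of finite rank.*

Part of the argument needs only that the associated variety lies in the nilpotent cone. This gives an analogue of Hilbert's basis theorem, which also covers non-admissible levels (cf. Theorem 5.3).

**Theorem C.** *Let $\mathcal V$ be a quasi-lisse quotient of a universal affine vertex algebra of non-critical level. Then every finitely generated weak $\mathcal V$-module is Noetherian.*

The closest predecessor of Theorem A is the work of Kashiwara and Tanisaki [KT], who related highest weight modules of positive level to equivariant holonomic $\mathcal D$-modules on $X$. Eicher [Ei] obtained relaxed highest weight modules from $\mathcal D$-modules on $X$. Localization theorems in other settings were proved at the critical level [RY], for $W$-algebras [DR], and for certain BRST reductions of free fields [ADS].

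As in [BB] and [KT], we tensor with integrable modules and use a Casimir operator, here the coset Hamiltonian of [GKO]. The difficulty is that this operator has no evident reason to be locally finite on an arbitrary weak module. We prove that it is, by showing that every nonzero weak module has a nonzero average with locally nilpotent action of the positive part. The averaging functors are Zuckerman functors in the form of [DV], and they extend the twisting functors of [FK]. The proof of non-vanishing is a cohomological version of the descent argument of Moy and Prasad [MP], which was categorified by Yang [Ya]. Viewing localization as a graded module over the projective coordinate ring follows [LR], and the passage across non-integral walls corresponds to the Radon transforms of [KT].

Throughout, $\mathbb N=\{1,2,\dots\}$ and $\mathbb N_0=\mathbb N\cup\{0\}$. Unadorned tensor products are taken over $\mathbb C$.

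## 1. Preliminaries

### 1.1. Affine Kac–Moody algebras

Let $\mathfrak g$ be a simple Lie algebra with Cartan subalgebra $\mathfrak h$, Weyl vector $\rho$ and normalized invariant form. Put $\widehat{\mathfrak g}=\mathfrak g(\!(t)\!)\oplus\mathbb Cc$ and $\widetilde{\mathfrak g}=\widehat{\mathfrak g}\oplus\mathbb Cd$, with Cartan subalgebras $\widehat{\mathfrak h}$ and $\widetilde{\mathfrak h}$. We write $\widehat\Pi$, $\widehat W$ and $\widehat\rho$ for the affine simple roots, Weyl group and Weyl vector. The restriction of a weight $\mu$ to $\mathfrak h$ is $\bar\mu$, so that $(\mu,\mu)=|\bar\mu|^2+2\mu(c)\mu(d)$ on $\widetilde{\mathfrak h}^*$.

Let $\widehat{\mathfrak g}=\mathfrak n_-\oplus\widehat{\mathfrak h}\oplus\mathfrak n_+$ be the standard triangular decomposition. Put $\mathfrak b_-=\mathfrak n_-\oplus\widehat{\mathfrak h}$ and $\mathfrak k_j=t^j\mathfrak g[[t]]$. A proper subset $\Sigma\subset\widehat\Pi$ gives a parabolic decomposition
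$$\widehat{\mathfrak g}=\mathfrak u_\Sigma^-\oplus\mathfrak l_\Sigma\oplus\mathfrak u_\Sigma,$$
where $\mathfrak l_\Sigma$ is finite-dimensional and reductive.

All $\widehat{\mathfrak g}$-modules are smooth, that is, every vector is killed by some $\mathfrak k_j$. Those of level $k$ are the weak modules over the universal affine vertex algebra $\mathcal V_k(\mathfrak g)$. We put $\kappa=k+h^\vee$ and always assume that $\kappa$ is a positive rational number.

Let $\{e_j\}$ and $\{f_j\}$ be dual bases of root vectors in $\mathfrak n_+$ and $\mathfrak n_-$. The shifted Sugawara operator $S=L_0+|\rho|^2/2\kappa$ satisfies
$$\kappa S=\tfrac12|h+\rho|^2+\sum_j f_je_j,\qquad [S,a]=-[d,a]\quad(a\in\widehat{\mathfrak g}).\tag{1.1}$$
Here $|h+\rho|^2\in U(\mathfrak h)$ denotes the polynomial $\bar\nu\mapsto|\bar\nu+\rho|^2$.

A linear map $\psi$ from a module to a vector space is a *highest weight functional of weight $\nu$* if $\psi(bm)=\nu(b)\psi(m)$ for all $b\in\mathfrak b_-$, where $\nu(\mathfrak n_-)=0$. By (1.1), such a map satisfies $\psi S=\frac{|\bar\nu+\rho|^2}{2\kappa}\psi$.

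### 1.2. Twists

Let $A$ be a commutative algebra and let $M$ be a module with a commuting action of $A$. Let $y$ be an $A$-multiple of a real root vector, or an element of $A\widehat\otimes\,\mathfrak n_+$. Put $g=\exp(\operatorname{ad}y)$. We denote by $M^g$ the module on which $a\in\widehat{\mathfrak g}$ acts as $g(a)$. The same notation is used for products of such automorphisms, so that $(M^g)^{g'}=M^{gg'}$.

**Lemma 1.1.**

i) *If $M$ is a module over a quotient $\mathcal V$ of $\mathcal V_k(\mathfrak g)$, then so is $M^g$.*

ii) *The Sugawara operator of $M^g$ is $S+d-g(d)$.*

iii) *If $L$ is an integrable module in the category $\mathcal O$, then $1\otimes\exp(-y)$ is an isomorphism $(M\otimes L)^g\to M^g\otimes L$.*

*Proof.* Twist $M[s]$ by $\exp(s\operatorname{ad}y)$. The operator $\partial_s-y$ commutes with the twisted action. Hence any mode $u$ of a vector of $\mathcal V_k(\mathfrak g)$ acts in the twisted module as $\sum_j\frac{s^j}{j!}(\operatorname{ad}y)^j(u)$, and this sum is finite on each vector. This proves (i). It also proves (ii), because $[y,S]=-[y,d]$. Part (iii) is clear. $\square$

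The letter $K$ always denotes an algebraically closed extension of $\mathbb C$, and $M_K=K\otimes M$. Modules over $K$ are also regarded as modules over $\mathbb C$. Let $\mathcal G(K)$ be the group generated by the root subgroups of the roots $\pm\alpha$, $\alpha\in\widehat\Pi$, over $K$. It contains all real root subgroups. Let $\dot W\subset\mathcal G(\mathbb C)$ be the subgroup generated by the standard lifts $\dot s_\alpha$ of the simple reflections.

### 1.3. Quasi-lisse affine vertex algebras

From now on, $\mathcal V=\mathcal V_k(\mathfrak g)/\mathcal I$ is *quasi-lisse*. For such a quotient, this means that its associated variety lies in the nilpotent cone [AK]. Our assumption on $\kappa$ excludes no non-critical level, since $\mathcal V_k(\mathfrak g)$ is simple for $\kappa\notin\mathbb Q_{\ge0}$ [GK]. By a $\mathcal V$-module we mean a weak module.

Let $\mathrm P$ be the set of $\nu\in\widehat{\mathfrak h}^*$ such that the simple highest weight module $L(\nu)$ is a $\mathcal V$-module. Let $\mathrm P^+$ be the subset on which $\langle\nu+\widehat\rho,\alpha^\vee\rangle\ge0$ for all $\alpha\in\widehat\Pi$.

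If $k$ is admissible, we use the following facts.

- The algebra $\mathcal L_k(\mathfrak g)$ is quasi-lisse [Ar1].
- Its set $\mathrm P$ is the set $\mathrm{Pr}_k$ of admissible weights whose integral root system is conjugate to that of $k\Lambda_0$ under the extended affine Weyl group [Ar2]. In particular, $\langle\nu+\widehat\rho,\gamma^\vee\rangle\notin-\mathbb N_0$ for $\nu\in\mathrm{Pr}_k$ and every positive real root $\gamma$.
- Its Zhu's algebra is the product of the distinct primitive quotients $U(\mathfrak g)/\operatorname{Ann}L(\bar\nu)$, $\nu\in\mathrm{Pr}_k$ [AvE, Theorem 3.4].
- For $\nu\in\mathrm{Pr}_k$, the maximal submodule of $M(\nu)$ is generated by singular vectors of weights $s_\beta\cdot\nu$, where $\beta$ runs over the simple roots of the integral root system of $\nu$ [KW].

**Lemma 1.2.** *For each $\Sigma$, some ideal of finite codimension in the center of $U(\mathfrak l_\Sigma)$ annihilates $M/\mathfrak u_\Sigma^-M$ and $M^{\mathfrak u_\Sigma}$ for all $\mathcal V$-modules $M$. For $\Sigma=\emptyset$, this ideal can be chosen with zero set $\mathrm P$, so $\mathrm P$ is finite. It can moreover be chosen radical if $\mathcal V=\mathcal L_k(\mathfrak g)$ with $k$ admissible.*

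*Proof.* Let $a\in\mathcal I$ be homogeneous of $\mathfrak h$-weight zero. Expand its degree zero mode in the Poincaré–Birkhoff–Witt order $\mathfrak u^-_\Sigma,\mathfrak l_\Sigma,\mathfrak u_\Sigma$. The result is an element $a_\Sigma\in U(\mathfrak l_\Sigma)$ plus monomials that begin in $\mathfrak u_\Sigma^-$ and end in $\mathfrak u_\Sigma$. Therefore the two-sided ideal $I_\Sigma$ generated by $c-k$ and all $a_\Sigma$ annihilates both spaces. Note that $a_\emptyset$ is the Harish-Chandra projection of $a_\Sigma$.

Write Zhu's algebra of $\mathcal V$ as $U(\mathfrak g)/I$. When $\Sigma$ is the set of simple roots of $\mathfrak g$, the elements $a_\Sigma$ span the zero weight space of $I$. By Zhu's theorem [Zh], the zero set of $I_\emptyset$ is therefore $\mathrm P$.

The associated variety of $I$ is contained in that of $\mathcal V$ [ALY], hence in the nilpotent cone. So $I$ meets the center of $U(\mathfrak g)$ in an ideal of finite codimension, and $I_\emptyset$ has finite codimension. In the admissible case, this central ideal is radical and supported at regular central characters. Its Harish-Chandra image then generates a radical ideal, so $I_\emptyset$ is radical.

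For general $\Sigma$, a simple highest weight $\mathfrak l_\Sigma$-module killed by $I_\Sigma$ has its highest weight in $\mathrm P$. Every primitive ideal annihilates a simple highest weight module [Du], so only finitely many primitive ideals contain $I_\Sigma$. As $U(\mathfrak l_\Sigma)$ is a Noetherian Jacobson ring, $I_\Sigma$ contains a product of them. $\square$

## 2. Free field functors

In this section we attach modules over Weyl algebras to $\widehat{\mathfrak g}$-modules, and study their behaviour under twists.

### 2.1. Weyl algebras

Let $\mathfrak a\subset\mathfrak n_+$ be an open $\widetilde{\mathfrak h}$-stable subalgebra. Let $\mathcal O_{\mathfrak a}$ be the algebra of regular functions on the pro-unipotent group $\exp\mathfrak a$, and let $x$ be its tautological point. The formulas
$$(\partial_y\varphi)(x)=\tfrac{d}{ds}\varphi(e^{-sy}x)\big|_{s=0},\qquad (r_y\varphi)(x)=\tfrac{d}{ds}\varphi(xe^{sy})\big|_{s=0}$$
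define two commuting locally nilpotent actions of $\mathfrak a$ on $\mathcal O_{\mathfrak a}$.

For a module $M$, put
$$M^\sharp=(\mathcal O_{\mathfrak a}\otimes M)^x.$$
We write $a\cdot u$ for this twisted action. It commutes with $\mathcal O_{\mathfrak a}$ and with the operators $\nabla_y=\partial_y\otimes1+1\otimes y$, $y\in\mathfrak a$. If $y\in\mathfrak a$ and $\operatorname{Ad}_xy=\sum\varphi_je_j$, then $r_y=-\sum\varphi_j\partial_{e_j}$. Putting $\nabla^y=\sum\varphi_j\nabla_{e_j}$, we get
$$y\cdot u=r_yu+\nabla^yu.\tag{2.1}$$

For $\mathfrak a=\mathfrak u_\Sigma$, write $\mathcal O_\Sigma=\mathcal O_{\mathfrak a}$, and let $\mathcal A_\Sigma=\mathcal O_\Sigma\rtimes U(\mathfrak u_\Sigma)$, where $y$ acts on functions as $\partial_y$. An $\mathcal A_\Sigma$-module is *smooth* if each vector is killed by some $\mathfrak k_j$. Through $\nabla$, the space
$$\mathbb F^\Sigma(M)=M^\sharp/\,\mathfrak u_\Sigma^-\cdot M^\sharp$$
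is a smooth module over $\mathcal A_\Sigma\otimes U(\mathfrak l_\Sigma)$. The functor $\mathbb F^\Sigma$ is right exact and commutes with direct sums.

**Lemma 2.1.** *If $M$ is finitely generated, then $\mathbb F^\Sigma(M)$ is a finitely generated and Noetherian $\mathcal A_\Sigma\otimes U(\mathfrak l_\Sigma)$-module.*

*Proof.* Every $a\in\widehat{\mathfrak g}$ has a unique decomposition
$$a=\sum_{e_j\in\mathfrak u_\Sigma}\varphi_je_j+\operatorname{Ad}_x(p),\qquad\varphi_j\in\mathcal O_\Sigma,\quad p\in\mathcal O_\Sigma\otimes(\mathfrak u_\Sigma^-\oplus\mathfrak l_\Sigma).\tag{2.2}$$
It gives
$$1\otimes am=\sum\varphi_j\nabla_{e_j}(1\otimes m)+p\cdot(1\otimes m).\tag{2.3}$$
So the images of generators of $M$ generate $\mathbb F^\Sigma(M)$.

Choose $j\ge2$ such that $\mathfrak k_j$ kills these generators. Then $\mathfrak k_j$ acts locally nilpotently on $\mathbb F^\Sigma(M)$. By descent along the torsor $\exp\mathfrak u_\Sigma\to\exp(\mathfrak u_\Sigma/\mathfrak k_j)$, taking $\mathfrak k_j$-invariants identifies the $\mathcal A_\Sigma$-modules with this property with the modules over the Weyl algebra of the finite-dimensional affine space $\exp(\mathfrak u_\Sigma/\mathfrak k_j)$. The tensor product of that Weyl algebra with $U(\mathfrak l_\Sigma)$ is Noetherian. $\square$

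For $\Sigma=\emptyset$ we write simply $\mathcal O$, $\mathcal A$ and $\mathbb F$. For $\nu\in\widehat{\mathfrak h}^*$, let $\mathbb F_\nu(M)$ be the largest quotient of $\mathbb F(M)$ on which $\widehat{\mathfrak h}$ acts by $\nu$. If $M$ is a $\mathcal V$-module, so is $M^\sharp$, and Lemma 1.2 has three consequences:

- $\mathbb F_\nu(M)=0$ for $\nu\notin\mathrm P$;
- $\mathbb F(M)=0$ if $\mathbb F_\nu(M)=0$ for all $\nu$;
- in the admissible case, $\mathbb F(M)=\bigoplus_{\nu\in\mathrm{Pr}_k}\mathbb F_\nu(M)$.

Evaluation at $x=1$ shows that $\mathbb F_\nu(M)\neq0$ for a highest weight module $M$ of highest weight $\nu$.

Using (2.2) with $\Sigma=\emptyset$, put
$$\pi_\nu(a)=\sum\varphi_j\partial_{e_j}+\nu(p).$$
These first order operators give the usual realization of the contragredient Verma module on $\mathcal O$. They therefore satisfy the commutation relations of $\widehat{\mathfrak g}$, and they make every smooth $\mathcal A$-module $N$ into a $\widehat{\mathfrak g}$-module $N_\nu$.

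The map $\mathrm{ev}\colon N_\nu^\sharp\to N$, $\varphi\otimes n\mapsto\varphi n$, is $\mathcal A$-linear, and it is a highest weight functional of weight $\nu$. By (2.3), the map $m\mapsto1\otimes m$ induces a homomorphism $M\to\mathbb F_\nu(M)_\nu$. Together these give
$$\operatorname{Hom}_{\mathcal A}(\mathbb F_\nu(M),N)=\operatorname{Hom}_{\widehat{\mathfrak g}}(M,N_\nu).\tag{2.4}$$

### 2.2. Change of chart

For an $\mathfrak l_\Sigma$-module $E$, define $F(E)$ and $F_\nu(E)$ by the same construction for the finite-dimensional Lie algebra $\mathfrak l_\Sigma$. Factoring $\exp\mathfrak n_+$ as $\exp\mathfrak u_\Sigma\cdot\exp(\mathfrak n_+\cap\mathfrak l_\Sigma)$ gives
$$\mathbb F(M)=F(\mathbb F^\Sigma(M)).$$
If $M$ is $K$-linear and $g\in\mathcal G(K)$ is a product of root elements of $\mathfrak l_\Sigma$, the substitution $x\mapsto gxg^{-1}$ gives an isomorphism of $\mathfrak l_\Sigma$-modules
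$$\mathbb F^\Sigma(M^g)\simeq\mathbb F^\Sigma(M)^g.\tag{2.5}$$

We recall the theorem of Beilinson and Bernstein [BB] for $\mathfrak l_\Sigma$. Let $E$ have the central character $\chi_\nu$ of the highest weight $\nu$. Its localization with twist $\nu$ has sections $F_\nu(E^{\dot w})$ over the $w$-translate of the big cell. If $\langle\nu+\widehat\rho,\gamma^\vee\rangle\notin-\mathbb N$ for all positive roots $\gamma$ of $\mathfrak l_\Sigma$, the global sections of the localization are $E$. If these numbers are also nonzero, localization is an equivalence of categories.

**Proposition 2.2.** *Let $M$ be a $\mathcal V$-module.*

i) *If $\mathbb F(M)=0$, then $\mathbb F^\Sigma(M_K^g)=0$ for all $\Sigma$, $K$ and $g\in\mathcal G(K)$.*

ii) *Let $\mathbb F_\nu(M)\ne0$, and let $\alpha\in\widehat\Pi$ satisfy $\langle\nu+\widehat\rho,\alpha^\vee\rangle\notin\mathbb N$. Then $\mathbb F_{s_\alpha\cdot\nu}(M^g)\ne0$ for $g=1$ or $g=\dot s_\alpha$.*

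*Proof.* i) First let $\Sigma=\{\alpha\}$, with $\mathfrak{sl}_2$-triple $(e,h,f)$, and put $E=\mathbb F^\Sigma(M)$. We have
$$0=F(E)=E[z]/(f+zh-z^2e)E[z].$$
For $m\in E$, write $m=(f+zh-z^2e)\sum z^jm_j$. Then $m=fm_0$, and $em_j=fm_{j+2}+hm_{j+1}$ for $j\ge0$. By descending induction, every $m_j$ lies in the submodule on which $e$ is locally nilpotent. Thus $e$ is locally nilpotent on $E$, and $E=fE$.

By Lemma 1.2, the Casimir element satisfies a polynomial equation on $E$, so $h$ satisfies one on $\ker e$. Hence $h$ is locally finite on $E$, with eigenvalues in a finite union of sets $a-2\mathbb N_0$. An eigenvalue of maximal real part would contradict $E=fE$. So $E=0$.

The vanishing of $\mathbb F(M)$ is therefore equivalent to that of $\mathbb F^{\{\alpha\}}(M)$. By (2.5), it is invariant under the generators of $\mathcal G(K)$, so $\mathbb F(M_K^g)=0$ for all $g$.

Finally, suppose that $\mathbb F^\Sigma(M_K^g)\ne0$. By Lemma 1.2, this module has a nonzero quotient with a central character. The localization of that quotient at a dominant weight is nonzero on some chart. Thus $\mathbb F(M_K^{g\dot w})\neq0$ for some $w$, a contradiction.

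ii) The largest quotient of $\mathbb F^{\{\alpha\}}(M)$ with central character $\chi_\nu$ is nonzero. The weight $s_\alpha\cdot\nu$ is dominant for $\mathfrak l_{\{\alpha\}}$. So the corresponding localization is nonzero on one of the two charts of $\mathbb P^1$. $\square$

**Corollary 2.3.** *All weights in $\mathrm P$ are rational. There is a finite subset $\dot W_0\subset\dot W$ such that, for every $\mathcal V$-module $M$ with $\mathbb F(M)\neq0$, we have $\mathbb F_\lambda(M^g)\ne0$ for some $\lambda\in\mathrm P^+$ and $g\in\dot W_0$.*

*Proof.* Proposition 2.2(ii), applied to $L(\nu)$, shows that $\nu\in\mathrm P$ implies $s_\alpha\cdot\nu\in\mathrm P$ whenever $\langle\nu+\widehat\rho,\alpha^\vee\rangle\notin\mathbb N$.

Suppose that $\nu\in\mathrm P$ is not rational. Choose $\eta\ne0$ in the coroot lattice, orthogonal to all roots of $\mathfrak g$ that pair rationally with $\bar\nu$. Every inversion of the translation $t_{n\eta}$ pairs irrationally with $\nu+\widehat\rho$. Following a reduced decomposition, we get $t_{n\eta}\cdot\nu=\nu+n\kappa\eta\in\mathrm P$ for all $n$. This contradicts the finiteness of $\mathrm P$.

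Since $\kappa>0$, the number $n(\nu)$ of positive real roots pairing negatively with $\nu+\widehat\rho$ is finite. A reflection in a simple root with negative pairing lowers it by one. By Proposition 2.2(ii), we may take for $\dot W_0$ the set of products of at most $\max_{\nu\in\mathrm P}n(\nu)$ elements $\dot s_\alpha$. $\square$

## 3. Averaging functors

We now show that every nonzero $\mathcal V$-module can be averaged to a nonzero module on which $\mathfrak n_+$ acts locally nilpotently.

### 3.1. Definition and first properties

Lie algebra cohomology is always continuous. Its cochains are $\Lambda^i\mathfrak a^\vee\otimes M$, where $\mathfrak a^\vee$ is the continuous dual. Let $M$ be $K$-linear, let $\mathfrak a$ be as in Section 2.1, and let $\chi$ be a continuous $K$-valued character of $\mathfrak a$. Define
$$\mathrm{Av}^i_{\mathfrak a,\chi}(M)=H^i(\mathfrak a,M^\sharp\otimes_KK_{-\chi}),$$
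where $\mathfrak a$ acts on $M^\sharp$ by $\nabla$. With the twisted action of $\widehat{\mathfrak g}$, this is a subquotient of a direct sum of copies of $M^\sharp$. It is thus a $\mathcal V$-module if $M$ is. We write $\mathrm{Av}^i$ when $\mathfrak a=\mathfrak n_+$ and $\chi=0$.

**Remark.** The same construction for a one-dimensional subalgebra $\mathbb Cf_\alpha$ gives, in degree one, $M[s]/(f_\alpha-\partial_s)M[s]\simeq M_{(f_\alpha)}/M$. This is the twisting functor $T_\alpha$ of [FK].

**Lemma 3.1.**

i) *The action $y\mapsto y-\chi(y)$ of $\mathfrak a$ on $\mathrm{Av}^i_{\mathfrak a,\chi}(M)$ is locally nilpotent.*

ii) *If $H^*(\mathfrak a,M\otimes_KK_{-\chi})\neq0$, then $\mathrm{Av}^*_{\mathfrak a,\chi}(M)\ne0$.*

iii) *For an integrable module $L$ in the category $\mathcal O$, we have $\mathrm{Av}^i(M\otimes L)\simeq\mathrm{Av}^i(M)\otimes L$.*

*Proof.* i) The defining complex is the de Rham complex of the connection $\nabla-\chi$ on $\exp\mathfrak a$. By (2.1), the operator $y-\chi(y)-r_y$ is its Lie derivative along the vector field $-r_y$. By Cartan's formula it is null-homotopic. So $y-\chi(y)$ acts on cohomology as $r_y$.

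ii) The de Rham complex of $\exp\mathfrak a$, trivialized by invariant forms, resolves the trivial $\mathfrak a$-module by direct sums of copies of $\mathcal O_{\mathfrak a}$. Tensor it with $M\otimes_KK_{-\chi}$ and use the spectral sequence of the resulting first quadrant double complex.

iii) The isomorphism $1\otimes x^{-1}\colon(M\otimes L)^\sharp\to M^\sharp\otimes L$ of Lemma 1.1 carries $\nabla_y$ to $\nabla_y\otimes1$. $\square$

### 3.2. Tame modules

For $\xi\in\mathfrak h_{\mathbb R}$, grade $\widehat{\mathfrak g}$ by $\deg(\mathfrak g_\alpha t^n)=\alpha(\xi)+n$, where $\mathfrak g_0=\mathfrak h$. Let $\mathfrak g_{\xi,r}$ and $\mathfrak g_{\xi,r+}$ be the closed spans of the elements of degree $\ge r$ and $>r$. Let $C$ be the closed fundamental alcove. For $\xi\in C$, we have $\mathfrak g_{\xi,0+}=\mathfrak u_\Sigma$, where $\Sigma$ is the set of simple roots of degree zero.

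Let $r>0$, and let $\chi$ be a $K$-valued functional on the abelian Lie algebra $\mathfrak g_{\xi,r}/\mathfrak g_{\xi,r+}$. Setting $t=1$ identifies this space with the component of degree $r$ in an $\mathbb R/\mathbb Z$-grading of $\mathfrak g$. The invariant form then identifies $\chi$ with an element $\eta_\chi\in\mathfrak g_K$ of degree $-r$. We call $\chi$ *nilpotent* if $\eta_\chi$ is nilpotent.

**Definition 3.2.** A module $M$ is *tame* if the following hold for all $K$ and $g\in\mathcal G(K)$.

- (T1) $H^*(\mathfrak g_{\xi,r},M_K^g\otimes_KK_{-\chi})=0$ for all $\xi\in C$, $r>0$ and non-nilpotent $\chi$.
- (T2) $\mathfrak h$ acts locally finitely with real eigenvalues on $\mathrm{Av}^*(M_K^g)$.

Tame modules are closed under filtered direct limits. They are also closed under tensoring with integrable highest weight modules $L$. For (T1), use Lemma 1.1(iii) and an exhaustive filtration of $L$ with trivial $\mathfrak n_+$-quotients. For (T2), use Lemma 3.1(iii).

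**Proposition 3.3.** *Every $\mathcal V$-module is tame.*

*Proof.* Every nonzero quotient of $\mathrm{Av}^i(M_K^g)$ has nonzero $\mathfrak n_+$-invariants. By Lemma 1.2, it contains a highest weight vector with weight in $\mathrm P$. So $\mathrm{Av}^i(M_K^g)$ has an exhaustive well-ordered filtration by highest weight modules, and (T2) follows from Corollary 2.3.

Suppose that the cohomology in (T1) is nonzero for some $\chi$. By Lemma 3.1, some $\mathcal V$-module contains a vector $v\ne0$ with $yv=\chi(y)v$ for all $y\in\mathfrak g_{\xi,r}$.

Consider a product of $s$ homogeneous elements of $\widehat{\mathfrak g}$ of total degree at least $sr$. It kills $v$ unless all its factors have degree exactly $r$. Indeed, otherwise some factor has degree greater than $r$, and we move that factor to the right. The commutators are shorter products of the same total degree, and they kill $v$ by induction.

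Let $P$ be a homogeneous invariant polynomial on $\mathfrak g$ of degree $s>0$. Since $\mathcal V$ is quasi-lisse, after replacing $P$ by a power we can find $a\in\mathcal I$ of conformal weight $s$ and $\mathfrak h$-weight zero, equal to $P$ evaluated on the $(-1)$-modes plus monomials of length less than $s$. If $sr\in\mathbb Z$, the mode of $a$ of degree $sr$ acts on $v$ by the scalar $P(\eta_\chi)$, so this scalar is zero. If $sr\notin\mathbb Z$, then $P(\eta_\chi)=0$ for degree reasons. Hence $\eta_\chi$ is nilpotent. $\square$

**Theorem 3.4.** *If $M$ is a nonzero tame module, then $\mathrm{Av}^*(M_K^g)\ne0$ for some $K$ and $g\in\mathcal G(K)$.*

*Proof.* We use two standard facts.

(a) If $\mathfrak a$ is an open ideal of $\mathfrak a'$, then $H^*(\mathfrak a',-)\neq0$ implies $H^*(\mathfrak a,-)\ne0$. This follows from the Hochschild–Serre spectral sequence.

(b) A non-acyclic complex $Q$ of flat modules over a commutative Noetherian ring $A$ has a non-acyclic fiber at some prime. To see this, choose an ideal $\mathfrak p$ maximal among those for which $Q/\mathfrak pQ$ is not acyclic. A filtration of $A/\mathfrak p$ with prime quotients shows that $\mathfrak p$ is prime. Every nonzero element of $A/\mathfrak p$ then acts invertibly on $H^*(Q/\mathfrak pQ)$, so this is the cohomology of the fiber.

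Let $D\subset C\times\mathbb R_{\ge0}$ be the set of pairs $(\xi,r)$ such that $H^*(\mathfrak g_{\xi,r+},M_K^g)\ne0$ for some $K$ and $g$. It is nonempty by smoothness. For $(\xi',r')$ close to $(\xi,r)$, we have
$$\mathfrak g_{\xi,r+}\subset\mathfrak g_{\xi',r'+}\subset\mathfrak g_{\xi,r}.$$
So $D$ is closed, by (a). Choose $(\xi,r)\in D$ with $r$ minimal. Let $M'=M_K^g$ be a corresponding module, and let $\Sigma$ be the set of simple roots of degree zero.

*We claim that $r=0$.* Suppose that $r>0$, and put $\mathfrak v=\mathfrak g_{\xi,r}/\mathfrak g_{\xi,r+}$. Let $\mathfrak v$ act on its symmetric algebra by minus multiplication. By the Koszul complex, the cohomology of $\mathfrak g_{\xi,r}$ with coefficients in $M'\otimes\operatorname{Sym}\mathfrak v$ is $H^*(\mathfrak g_{\xi,r+},M')$, up to a shift. By (b), after enlarging $K$ there is a character $\chi$ with
$$H^*(\mathfrak g_{\xi,r},M'\otimes_KK_{-\chi})\ne0.$$
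By (T1), $\chi$ is nilpotent.

The graded Jacobson–Morozov theorem gives a semisimple element $H\in\mathfrak g_K$ of degree zero, with integer eigenvalues, such that $[H,\eta_\chi]=2\eta_\chi$. Twisting $M'$ by root elements of $\mathfrak l_\Sigma$, we may assume that $H\in\mathfrak h_{\mathbb Q}$.

Put $\xi'=\xi+\varepsilon H$ with $\varepsilon>0$ small. Then $\mathfrak g_{\xi',r}$ lies between $\mathfrak g_{\xi,r+}$ and $\mathfrak g_{\xi,r}$, and $\chi$ vanishes on it. By (a), $H^*(\mathfrak g_{\xi',r},M')\neq0$. But $\mathfrak g_{\xi',r}=\mathfrak g_{\xi',r'+}$ for some $0<r'<r$, and a twist by an element of $\dot W$ moves $\xi'$ into $C$. This contradicts the minimality of $r$.

Thus $H^*(\mathfrak u_\Sigma,M')\ne0$. Let $q$ be the lowest degree in which it is nonzero. Let $\mathcal B$ be the flag variety of $\mathfrak l_\Sigma$ over $K$, and put $n=\dim\mathcal B$. For $b\in\mathcal B$, let $\mathfrak n_b\subset\mathfrak l_\Sigma$ be the corresponding nilradical. The cochain complexes of $\mathfrak n_b\oplus\mathfrak u_\Sigma$ with coefficients in $M'$ form a complex of flat sheaves on $\mathcal B$. Tensor it with the canonical bundle.

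Since the bundle $\mathfrak n_b$ is the cotangent bundle, the Hochschild–Serre filtration of this complex has graded pieces
$$\Omega_{\mathcal B}^{n-p}\otimes_K C^{\bullet-p}(\mathfrak u_\Sigma,M'),\qquad 0\le p\le n.$$
The cohomology of $\Omega^{n-p}_{\mathcal B}$ is concentrated in degree $n-p$. So every piece has hypercohomology only in degrees $\ge n+q$. The piece with $p=n$ is a subcomplex, and its hypercohomology in degree $n+q$ is nonzero. Hence the whole complex is not acyclic.

By (b), after enlarging $K$, we have $H^*(\mathfrak n_b\oplus\mathfrak u_\Sigma,M')\ne0$ for some $b$. This subalgebra is conjugate to $\mathfrak n_+$ under $\mathcal G(K)$, and Lemma 3.1(ii) finishes the proof. $\square$

## 4. Tensoring with integrable modules

In this section we use Theorem 3.4 to control a Casimir operator, and deduce that localization is exact.

### 4.1. The Casimir operator

Let $M$ have level $k$, and let $L$ be an integrable $\widetilde{\mathfrak g}$-module of level $\ell>0$ in the category $\mathcal O$. On $M\otimes L$, define
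$$\Omega=\Omega_{M,L}=S\otimes1-1\otimes d-S,$$
where the last $S$ belongs to the diagonal action. By (1.1), $\Omega$ commutes with $\widehat{\mathfrak g}$. It is natural in $M$ and $L$, and
$$\Omega_{M,L\otimes L'}=\Omega_{M,L}\otimes1+\Omega_{M\otimes L,L'}.\tag{4.1}$$
The two summands commute. By Lemma 1.1(ii), the isomorphism of Lemma 1.1(iii) intertwines $\Omega_{M,L}$ with $\Omega_{M^g,L}$. So the isomorphism of Lemma 3.1(iii) also respects $\Omega$.

For a weight $\nu$ of level $k$ and a weight $\mu$ of $L$, put
$$\begin{aligned}\omega(\nu,\mu)&=\frac{|\bar\nu+\rho|^2}{2\kappa}-\mu(d)-\frac{|\bar\nu+\bar\mu+\rho|^2}{2(\kappa+\ell)}\\&=\frac{\kappa\ell}{2(\kappa+\ell)}\left|\frac{\bar\nu+\rho}{\kappa}-\frac{\bar\mu}{\ell}\right|^2-\frac{(\mu,\mu)}{2\ell}.\end{aligned}\tag{4.2}$$
The weights $\mu$ of an integrable module $L(\Lambda)$ satisfy $(\mu,\mu)\le(\Lambda,\Lambda)$, with equality only on $\widehat W\Lambda$ [Kac, Proposition 11.4].

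**Proposition 4.1.** *Let $M$ be tame, and let $\Lambda\in\widetilde{\mathfrak h}^*$ be real, dominant and integral of level $\ell>0$. Then $\Omega$ is locally finite on $M\otimes L(\Lambda)$. Its eigenvalues are real and at least $-(\Lambda,\Lambda)/2\ell$.*

*Proof.* Write $L=L(\Lambda)$. Let $\mathcal S$ be the multiplicative set generated by the operators $\Omega-\omega$ with $\omega\ge-(\Lambda,\Lambda)/2\ell$. We must show that $Q=\mathcal S^{-1}(M\otimes L)$ is zero.

The module $M(\nu)\otimes L$ has an exhaustive filtration by Verma modules $M(\nu+\mu)$, on which $\Omega$ acts by $\omega(\nu,\mu)$. By (4.2), the functor $\mathcal S^{-1}(-\otimes L)$ therefore kills all highest weight modules with real highest weight.

By (T2) and Lemma 3.1(i), $\mathrm{Av}^i(M_K^g)$ has an exhaustive well-ordered filtration by such modules. Hence
$$\mathrm{Av}^i(Q_K^g)\simeq\mathcal S^{-1}\big(\mathrm{Av}^i(M_K^g)\otimes L\big)=0$$
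for all $i$, $K$ and $g$. But $Q$ is a filtered direct limit of copies of $M\otimes L$, so it is tame. Theorem 3.4 gives $Q=0$. $\square$

### 4.2. Exactness

Fix $\lambda\in\mathrm P^+$, and let $\Sigma$ be the set of simple roots orthogonal to $\lambda+\widehat\rho$. By Corollary 2.3, some positive multiple of $\lambda+\widehat\rho$ is integral. Extend such a multiple to $\Lambda\in\widetilde{\mathfrak h}^*$ so that $(\Lambda,\Lambda)=0$.

Put $R_n=L(n\Lambda)$, and let $v^*$ be its highest weight covector. We embed $R_n$ into $\mathcal O_\Sigma$ by $v\mapsto v^*(x^{-1}v)$. Then $R_n\subset R_{n+1}$, and multiplication of functions induces the Cartan projection $R_n\otimes R_{n'}\to R_{n+n'}$. In each fixed depth, $R_n$ agrees with the generalized Verma module for large $n$. So $\bigcup R_n=\mathcal O_\Sigma$, and
$$M^\sharp=\bigcup_n M\otimes R_n.$$

Define
$$B=\tfrac12|h-\bar\lambda|^2+\sum_jf_je_j.$$
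On $\mathbb F^\Sigma(M)$, only the terms with $e_j\in\mathfrak l_\Sigma$ survive. The resulting element of $U(\mathfrak l_\Sigma)$ is central, because (1.1) gives $[B,a]=-(\gamma,\lambda+\widehat\rho)a$ for a root vector $a$ of root $\gamma$. It acts by zero on modules with central character $\chi_\lambda$.

For a $\mathcal V$-module $M$, let $\mathbb G_\lambda(M)$ be the generalized kernel of $B$ on $\mathbb F^\Sigma(M)$. By Lemma 1.2, it is a natural direct summand. We have
$$\mathbb F_\lambda(M)\ne0\ \Longrightarrow\ \mathbb G_\lambda(M)\neq0.\tag{4.3}$$
In the admissible case $\Sigma=\emptyset$, and $B$ acts on $\mathbb F_\nu(M)$ by $\frac12|\bar\nu-\bar\lambda|^2$. So in that case $\mathbb G_\lambda=\mathbb F_\lambda$.

By Proposition 4.1, for $n\geq1$ we have a natural decomposition
$$M\otimes R_n=(M\otimes R_n)_0\oplus(M\otimes R_n)_+$$
into the generalized kernel of $\Omega$ and the sum of its generalized eigenspaces with positive eigenvalues.

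**Theorem 4.2.** *Let $M$ be a $\mathcal V$-module. Multiplication by $R_{n'}$ carries $(M\otimes R_n)_+$ into $(M\otimes R_{n+n'})_+$. If $J=\bigcup_n(M\otimes R_n)_+$, then*
$$M^\sharp/J\simeq\mathbb G_\lambda(M)$$
*naturally in $M$. In particular, $\mathbb G_\lambda$ is exact on $\mathcal V$-modules.*

*Proof.* Apply (4.1) to $M\otimes R_n\otimes R_{n'}$. The module $M\otimes R_n$ is tame, so both summands are locally finite with non-negative eigenvalues. Thus $(M\otimes R_n)_+\otimes R_{n'}$ lies in the positive part for the total operator. Naturality of $\Omega$ under the Cartan projection gives the first assertion. In particular, $J$ is an $\mathcal O_\Sigma$-submodule of $M^\sharp$.

*Step 1: a formula for $\Omega$.* Let $\ell$ be the level of $R_n$, and put $\psi=1\otimes v^*\colon M^\sharp\otimes R_n\to M^\sharp$. Since $v^*\mathfrak n_-=0$, formula (1.1) for the diagonal action gives
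$$(\kappa+\ell)\psi S=\Big(\tfrac12|h+n\bar\Lambda+\rho|^2+\sum_j f_je_j\Big)\psi+\sum_jf_j\otimes v^*e_j.$$
Substituting $n\bar\Lambda=\frac\ell\kappa(\bar\lambda+\rho)$ and $n\Lambda(d)=-|n\bar\Lambda|^2/2\ell$, we obtain
$$(\kappa+\ell)\psi\Omega=\frac\ell\kappa B\psi-\sum_jf_j\otimes v^*e_j.$$
Here $v^*e_j=0$ for $e_j\in\mathfrak l_\Sigma$. Apply this identity to $m\otimes x^{-1}v$, where $v\in R_n$ corresponds to the function $\varphi$. As $v^*(e_jx^{-1}v)=-r_{e_j}\varphi$, we get in $M^\sharp$
$$(\kappa+\ell)\,\Omega(\varphi\otimes m)=\frac\ell\kappa\,B\cdot(\varphi\otimes m)+\sum_{e_j\in\mathfrak u_\Sigma}f_j\cdot(r_{e_j}\varphi\otimes m).\tag{4.4}$$

*Step 2: $J$ contains $\mathfrak u_\Sigma^-\cdot M^\sharp$.* Let $Z$ be the generalized kernel of the total operator $\Omega$ on $M\otimes R_n\otimes R_n$. Every simple summand $L(\Lambda')$ of $R_n\otimes R_n$ other than $R_{2n}$ satisfies $(\Lambda',\Lambda')<0$, since $\Lambda'$ is a dominant weight of $R_n\otimes R_n$ different from $2n\Lambda$. By Proposition 4.1, $Z\subset M\otimes R_{2n}$. Hence the flip $\tau$ of the last two factors is the identity on $Z$.

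Put $\Omega_1=\Omega_{M,R_n}\otimes1$ and $\Omega_2=\tau\Omega_1\tau$. Both commute with $\Omega$, and they agree on $Z$. So the image of $\Omega_1-\Omega_2$ lies in the positive part for $\Omega$, and multiplication sends it into $J$.

Apply $\Omega_1-\Omega_2$ to $m\otimes\varphi\otimes1$. Since $B$ is $\mathcal O_\Sigma$-linear, (4.4) gives
$$\sum_{e_j\in\mathfrak u_\Sigma}(r_{e_j}\varphi)\,f_j\cdot(1\otimes m)\in J\qquad\text{for all }\varphi\in\mathcal O_\Sigma.$$
The differentials $d\varphi$ generate the module of $1$-forms on $\exp\mathfrak u_\Sigma$. This module is free on the basis dual to the vector fields $r_{e_j}$. Therefore each $f_j\cdot(1\otimes m)$ lies in $J$, which proves Step 2.

*Step 3.* By (4.4), the map $M\otimes R_n\to\mathbb F^\Sigma(M)$ intertwines $\Omega$ with a positive multiple of $B$. The images of these maps exhaust $\mathbb F^\Sigma(M)$. So the image of $J$ is exactly the summand on which $B$ is invertible. Together with Step 2, this gives $M^\sharp/J\simeq\mathbb G_\lambda(M)$.

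Finally, $M^\sharp/J$ is the direct limit of the spaces $(M\otimes R_n)/(M\otimes R_n)_+$, and each of them is an exact functor of $M$. $\square$

## 5. Modules over quasi-lisse affine vertex algebras

We now combine Sections 3 and 4 to prove Theorem C and the first part of Theorem B.

**Theorem 5.1.** *If $M$ is a nonzero $\mathcal V$-module, then $\mathbb F(M)\ne0$.*

*Proof.* Let $\mathcal Z$ be the class of $\mathcal V$-modules killed by $\mathbb F$. It is closed under direct sums and quotients. By Proposition 2.2(i), it is closed under $M\mapsto M_K^g$. It is closed under $M\mapsto M^\sharp$ for $\mathfrak a=\mathfrak n_+$, because the substitution $(x,x')\mapsto(x,xx')$ identifies $\mathbb F(M^\sharp)$ with $\mathcal O\otimes\mathbb F(M)$.

It is also closed under submodules. Let $M'\subset M$ with $\mathbb F(M')\ne0$. By Corollary 2.3 and (4.3), $\mathbb G_\lambda(M'^g)\ne0$ for some $\lambda$ and $g$. By Theorem 4.2, $\mathbb G_\lambda(M^g)\ne0$, so $\mathbb F^\Sigma(M^g)\neq0$. Proposition 2.2(i) then gives $\mathbb F(M)\ne0$.

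Consequently, if $M\in\mathcal Z$, then every $\mathrm{Av}^i(M_K^g)$ lies in $\mathcal Z$. If such an average were nonzero, it would contain a highest weight submodule, and no highest weight module lies in $\mathcal Z$. So all the averages vanish, and $M=0$ by Proposition 3.3 and Theorem 3.4. $\square$

Together with Corollary 2.3 and (4.3), this gives the following.

**Corollary 5.2.** *If $M$ is a $\mathcal V$-module with $\mathbb G_\lambda(M^g)=0$ for all $\lambda\in\mathrm P^+$ and $g\in\dot W_0$, then $M=0$.*

**Theorem 5.3.** *Every finitely generated $\mathcal V$-module is Noetherian.*

*Proof.* Let $M_1\subset M_2\subset\cdots$ be submodules of a finitely generated module $M$. Fix $\lambda\in\mathrm P^+$ and $g\in\dot W_0$. By Lemma 2.1, the images of $\mathbb F^\Sigma(M_i^g)$ in $\mathbb F^\Sigma(M^g)$ stabilize. Their projections to $\mathbb G_\lambda(M^g)$ are the subspaces $\mathbb G_\lambda(M_i^g)$, so these stabilize too. By exactness,
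$$\mathbb G_\lambda\big((M_{i+1}/M_i)^g\big)=0$$
for large $i$. There are only finitely many pairs $(\lambda,g)$, so Corollary 5.2 gives $M_{i+1}=M_i$ for large $i$. $\square$

**Theorem 5.4.** *Let $k$ be admissible. Then $\mathbb F=\bigoplus_{\nu\in\mathrm{Pr}_k}\mathbb F_\nu$ is exact and faithful on $\mathcal E(\mathcal L_k(\mathfrak g))$, and it preserves finite generation. The natural map $M\to\bigoplus_\nu\mathbb F_\nu(M)_\nu$ is injective.*

*Proof.* We show that $\mathbb F_\nu$ is exact by induction on the number $n(\nu)$ from the proof of Corollary 2.3. The case $n(\nu)=0$ is Theorem 4.2.

Otherwise, choose $\alpha\in\widehat\Pi$ with $\langle\nu+\widehat\rho,\alpha^\vee\rangle<0$. This number is not an integer, by admissibility. Put $\nu'=s_\alpha\cdot\nu$. Then $\nu'\in\mathrm{Pr}_k$ and $n(\nu')<n(\nu)$. Let $E(M)$ be the largest quotient of $\mathbb F^{\{\alpha\}}(M)$ with central character $\chi_\nu=\chi_{\nu'}$. Localization on $\mathbb P^1$ is an equivalence for both twists $\nu$ and $\nu'$.

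Let $M'\subset M$. By induction and (2.5), the map $E(M')\to E(M)$ becomes injective on both charts for the twist $\nu'$. So it is injective. It then remains injective after applying $F_\nu$. This proves exactness.

Faithfulness follows from Theorem 5.1, and finite generation from Lemma 2.1. If $M'$ is the kernel of $M\to\mathbb F(M)$, then $\mathbb F(M')\to\mathbb F(M)$ is injective and vanishes on generators. Hence $\mathbb F(M')=0$, and so $M'=0$. $\square$

In particular, the length of $M$ is at most that of the $\mathcal A$-module $\mathbb F(M)$. It is therefore finite whenever $\mathbb F(M)$ is pulled back from a holonomic module over a Weyl algebra of finite rank.

## 6. Localization at admissible level

In this section $k$ is admissible and $\mathcal V=\mathcal L_k(\mathfrak g)$. We first identify the $\mathcal V$-modules inside a module over the Weyl algebra, and then pass to the flag scheme.

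### 6.1. The BGG equations

Let $\nu\in\mathrm{Pr}_k$. Write the singular vectors generating the maximal submodule of $M(\nu)$ as elements of $U(\mathfrak n_-)$ applied to the highest weight vector. Let $\Theta_\beta\in U(\mathfrak n_+)$ be their images under the Chevalley anti-involution.

The assignment $y\mapsto-r_y$ extends to an anti-homomorphism $u\mapsto u^R$ from $U(\mathfrak n_+)$ to the operators on any smooth $\mathcal A$-module $N$. We define
$$\mathrm{Sol}_\nu(N)=\{n\in N;\ \Theta_\beta^R\,n=0\text{ for all }\beta\}.$$

**Lemma 6.1.** *The space $\mathrm{Sol}_\nu(N)$ is the largest $\widehat{\mathfrak g}$-submodule of $N_\nu$ that is an $\mathcal L_k(\mathfrak g)$-module.*

*Proof.* The operators $\nabla^y$ commute with the twisted action. So (2.1) and induction give
$$\mathrm{ev}\big(u\cdot(1\otimes n)\big)=u^Rn\qquad\text{for }u\in U(\mathfrak n_+).\tag{6.1}$$

Let $M\subset N_\nu$ be a $\mathcal V$-submodule. The map $\mathrm{ev}\circ\Theta_\beta$ is a highest weight functional on $M^\sharp$ of weight $s_\beta\cdot\nu$. This weight is not in $\mathrm{Pr}_k$, so the functional vanishes by Lemma 1.2. By (6.1), $M\subset\mathrm{Sol}_\nu(N)$.

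For the converse, let $\mathcal K$ be the right ideal in the enveloping algebra of $\mathfrak g[t,t^{-1}]\oplus\mathbb Cc$ that annihilates the highest weight covector of $L(\nu)$. It is generated by the $\Theta_\beta$ and the elements $b-\nu(b)$, $b\in\mathfrak b_-$. By (6.1), a vector $n$ is a solution if and only if $\mathrm{ev}(\mathcal K\cdot(1\otimes n))=0$.

The set of $u\in N_\nu^\sharp$ with $\mathrm{ev}(\mathcal K\cdot u)=0$ is stable under $\mathcal O$ and the twisted action, hence also under the untwisted action. So $M=\mathrm{Sol}_\nu(N)$ is a submodule, and $\mathrm{ev}(\mathcal K\cdot M^\sharp)=0$.

Take a mode of a vector of $\mathcal I$, homogeneous for $\widetilde{\mathfrak h}$. In Poincaré–Birkhoff–Witt order, it is the sum of monomials beginning in $\mathfrak n_-$ and a finite expression $u$ in $\widehat{\mathfrak h}\oplus\mathfrak n_+$. The mode kills $L(\nu)$, so $u\in\mathcal K$. Therefore $\mathrm{ev}$ vanishes on the submodule $Q\subset M^\sharp$ spanned by the images of all such modes.

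The quotient $M^\sharp/Q$ is an $\mathcal O$-linear $\mathcal V$-module. By Lemma 1.1(i), so is its twist by $x^{-1}$. Hence $1\otimes a_{(j)}m\in Q$ for all $a\in\mathcal I$ and $m\in M$. Applying $\mathrm{ev}$ gives $a_{(j)}m=0$. $\square$

Theorem 5.4 and Lemma 6.1 prove parts (i) and (ii) of Theorem B. For the remaining results we need the following lemma, in which $R_n$ is attached to $\lambda$ as in Section 4.2.

**Lemma 6.2.** *Let $\lambda,\nu\in\mathrm{Pr}_k^+$, and let $M\subset N_\nu$ be a $\mathcal V$-submodule.*

i) *If $\nu\ne\lambda$, then $(M\otimes R_n)_0=0$.*

ii) *If $\nu=\lambda$, then $\mathrm{ev}$ is injective on $(M\otimes R_n)_0$. In particular, $\mathbb F_\lambda(M)\to N$ is injective.*

*Proof.* In case (i), put $Q=(M\otimes R_n)_0$. In case (ii), let $Q$ be the kernel of $\mathrm{ev}$ on this space. By the Leibniz rule, $\mathrm{ev}\colon M\otimes R_n\to N_{\nu+n\Lambda}$ is a $\widehat{\mathfrak g}$-homomorphism. In case (ii) it satisfies $\mathrm{ev}\circ\Omega=0$, by (4.4). So in both cases $Q$ is a submodule stable under $\Omega$, and $\Omega$ is locally nilpotent on it.

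Consider the composite
$$\Psi\colon Q^\sharp\hookrightarrow M^\sharp\otimes R_n\xrightarrow{\ \mathrm{ev}\otimes1\ }N\otimes R_n.$$
On $1\otimes Q$, it is the inclusion into $N\otimes R_n$ followed by the automorphism $x^{-1}$. So if $Q\ne0$, then $\Psi\neq0$.

Suppose this is so. Choose a weight $\mu$ of $R_n$ that is maximal among those for which the $\mu$-component $\psi$ of $\Psi$ is nonzero. By maximality, $\psi$ is a highest weight functional on $Q^\sharp$ of weight $\nu+\mu$. Evaluating the three terms of $\Omega$ gives
$$\psi\Omega=\omega(\nu,\mu)\psi.$$
As $\Omega$ is locally nilpotent, $\omega(\nu,\mu)=0$.

Both terms in the last line of (4.2) are non-negative, so both vanish. Hence $\mu=w(n\Lambda)$ for some $w\in\widehat W$, and $\nu+\widehat\rho=w(\lambda+\widehat\rho)$ in $\widehat{\mathfrak h}^*$. Both $\nu+\widehat\rho$ and $\lambda+\widehat\rho$ are strictly dominant of positive level, so $w=1$ and $\nu=\lambda$. This proves (i).

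In case (ii), the $n\Lambda$-component of $\Psi$ is the $\mathcal O$-linear extension of $\mathrm{ev}|_Q=0$. This contradicts the choice of $\mu$, so $Q=0$. The last assertion follows from Theorem 4.2. $\square$

### 6.2. The flag scheme

Fix $\lambda\in\mathrm{Pr}_k^+$. Put $R=\bigoplus_{n\geq0}R_n$, and let $\sigma\in R_1$ be the highest weight vector. The Lie algebra $\widehat{\mathfrak g}$ acts on $R$ by derivations. For $g\in\dot W$, let $X_g\subset\operatorname{Proj}R$ be the affine open set where $g\sigma\ne0$. The union
$$X=\bigcup_{g\in\dot W}X_g$$
is Kashiwara's flag scheme [Kas], and $X_1=\operatorname{Spec}\mathcal O$ is its big cell.

A *$\mathcal D_\lambda$-module* is a quasi-coherent sheaf $\mathcal M$ on $X$ with an action of $\widehat{\mathfrak g}$ satisfying the Leibniz rule and the following condition. For every $g$, the module $\mathcal M(X_g)^g$, regarded as an $\mathcal O$-module through $g$, has the form $N_\lambda$ for a smooth $\mathcal A$-module $N$. This is the usual notion of a twisted $\mathcal D$-module, with smoothness imposed on each chart.

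A *global solution* is a global section that is killed by some $\mathfrak k_j$ and solves the BGG equations on every chart. By Lemma 6.1, the space $\mathrm{Sol}(\mathcal M)$ of global solutions is the largest $\mathcal V$-submodule of $\Gamma(X,\mathcal M)$. Let $\mathcal M^{\rm sol}(\mathcal D_\lambda)$ be the full subcategory of $\mathcal D_\lambda$-modules generated over $\mathcal O_X$ by their global solutions.

For a $\mathcal V$-module $M$, let $\mathrm{Loc}_\lambda(M)$ be the sheaf associated with the graded $R$-module
$$\bigoplus_{n\geq1}(M\otimes R_n)/(M\otimes R_n)_+.$$
It is a quotient of $\mathcal O_X\otimes M$. By Theorem 4.2 and the compatibility of $\Omega$ with twists,
$$\mathrm{Loc}_\lambda(M)(X_g)\simeq\mathbb F_\lambda(M^g).$$
So $\mathrm{Loc}_\lambda$ is an exact functor to $\mathcal M^{\rm sol}(\mathcal D_\lambda)$. Applying (2.4) on each chart shows that it is left adjoint to $\mathrm{Sol}$.

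**Proposition 6.3.** *Let $\mathcal M$ be a $\mathcal D_\lambda$-module, and let $M\subset\mathrm{Sol}(\mathcal M)$ be a submodule. Then $\mathrm{Loc}_\lambda(M)\to\mathcal M$ is injective, and $\mathrm{Loc}_{\lambda'}(M)=0$ for every other $\lambda'\in\mathrm{Pr}_k^+$.*

*Proof.* Let $M_g$ be the image of $M$ in $\mathcal M(X_g)$. Lemma 6.2(i) gives $\mathrm{Loc}_{\lambda'}(M_g)=0$. We claim that
$$\mathrm{Loc}_\lambda(M_g)(X_{g'})\to\mathcal M(X_g\cap X_{g'})\tag{6.2}$$
is injective for all $g'$.

After a twist, we may assume that $g=1$. Put $\sigma'=g'\sigma$. A section in the kernel has the form $u/\sigma'^n$ with $u\in M_1\otimes R_n$. It satisfies $\mathrm{ev}(\sigma'^ju)=0$ for some $j$. The map $\mathrm{ev}$ kills the positive part, and it is injective on the zero part by Lemma 6.2(ii). So $\sigma'^ju\in(M_1\otimes R_{n+j})_+$, and the section is zero.

For a finite subset $T\subset\dot W$, let $M_T$ be the image of $M$ in $\bigoplus_{g\in T}M_g$. By exactness and (6.2), we have $\mathrm{Loc}_{\lambda'}(M_T)=0$ and
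$$\mathrm{Loc}_\lambda(M_T)(X_{g'})\subset\bigoplus_{g\in T}\mathcal M(X_g\cap X_{g'}).\tag{6.3}$$

Let $T\supset\dot W_0$, and let $M'$ be the kernel of $M_T\to M_{\dot W_0}$. Its elements vanish on $X_{g'}$ for every $g'\in\dot W_0$. By (6.3), $\mathrm{Loc}_\lambda(M')(X_{g'})=0$ for these $g'$. Corollary 5.2 then gives $M'=0$.

As $T$ was arbitrary, $M=M_{\dot W_0}$. Both assertions now follow by taking $T=\dot W_0$. $\square$

**Theorem 6.4.** *The functor*
$$\mathrm{Loc}=(\mathrm{Loc}_\lambda)_\lambda\colon\mathcal E(\mathcal L_k(\mathfrak g))\to\prod_{\lambda\in\mathrm{Pr}_k^+}\mathcal M^{\rm sol}(\mathcal D_\lambda)$$
*is an equivalence, with inverse $(\mathcal M_\lambda)_\lambda\mapsto\bigoplus_\lambda\mathrm{Sol}(\mathcal M_\lambda)$. Each $\mathcal M^{\rm sol}(\mathcal D_\lambda)$ is closed under subquotients.*

*Proof.* The two functors are adjoint. The counit is injective by Proposition 6.3, and it is surjective by the definition of $\mathcal M^{\rm sol}(\mathcal D_\lambda)$. So it is an isomorphism. The triangle identity then shows that $\mathrm{Loc}$ sends the unit to an isomorphism. The functor $\mathrm{Loc}$ is exact, and it kills no nonzero module by Corollary 5.2. Hence the unit is an isomorphism.

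Closure under quotients is clear. Let $\mathcal M'\subset\mathrm{Loc}_\lambda(M)$ be a $\mathcal D_\lambda$-submodule, and let $M'$ be the kernel of $M\to\mathrm{Sol}(\mathrm{Loc}_\lambda(M)/\mathcal M')$. By Proposition 6.3, the surjection
$$\mathrm{Loc}_\lambda(M/M')\to\mathrm{Loc}_\lambda(M)/\mathcal M'$$
is injective. Therefore $\mathcal M'=\mathrm{Loc}_\lambda(M')$. $\square$

### 6.3. Simple modules

By Theorem 6.4, the simple weak $\mathcal L_k(\mathfrak g)$-modules correspond bijectively to the simple $\mathcal D_\lambda$-modules, $\lambda\in\mathrm{Pr}_k^+$, that have a nonzero global solution. A single chart is enough to recover each of them.

**Corollary 6.5.** *Let $M$ be a simple weak $\mathcal L_k(\mathfrak g)$-module. There are $\lambda\in\mathrm{Pr}_k^+$ and $g\in\dot W_0$ such that $N=\mathbb F_\lambda(M^g)$ is nonzero. For any such pair, $N$ is a simple $\mathcal A$-module pulled back from a Weyl algebra of finite rank, and $M^g$ is the unique simple submodule of $\mathrm{Sol}_\lambda(N)$.*

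*Proof.* The pair exists by Corollary 5.2. Replace $M$ by $M^g$.

Let $N'$ be a nonzero quotient of $N$. It is generated by the image of $M$, so $M$ embeds into $N'_\lambda$. By Lemma 6.2(ii), the map $N=\mathbb F_\lambda(M)\to N'$ is injective. Hence $N$ is simple. It descends to a Weyl algebra of finite rank, as in the proof of Lemma 2.1.

Let $M'\subset\mathrm{Sol}_\lambda(N)$ be a nonzero submodule. The map $\mathbb F_\lambda(M+M')\to N$ is injective by Lemma 6.2(ii). Both $\mathbb F_\lambda(M)$ and $\mathbb F_\lambda(M')$ map onto the simple module $N$. By exactness, $\mathbb F_\lambda(M\cap M')=N$. So $M\cap M'\ne0$, and therefore $M\subset M'$. $\square$

This proves part (iii) of Theorem B.
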